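\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,vlined]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\rad}{\mathsf{rad}}
\newcommand{\conn}{\mathsf{conn}}
\newcommand{\open}{\mathsf{open}}
\newcommand{\out}{\mathsf{out}}
\newcommand{\load}{\mathsf{load}}
\newcommand{\gain}{\mathsf{gain}}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\Carve}{\mathtt{Carve}}

\begin{document}
\title{A Polynomial-Time Approximation Scheme for\\ Sum-of-Radii Facility Location in General Metrics}
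\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the \textsc{Sum of Radii} problem with non-uniform opening costs. Given clients and facilities in a metric space, the goal is to open at most $k$ facilities and assign the clients to them at minimum cost, where every open facility pays its opening cost plus the distance to its farthest client.

The problem has had a quasi-polynomial-time approximation scheme since 2008, but, to our knowledge, the best ratio achieved in polynomial time is $3+\eps$. We close this gap by giving a randomized algorithm that, in an arbitrary metric, computes a $(1+\eps)$-approximate solution in time $n^{\Oh(\log(1/\eps))}$. The exponent is asymptotically optimal under the randomized Exponential Time Hypothesis. The scheme extends to outliers, lower bounds and fairness constraints, and to the variant of \textsc{Facility Location} in which every facility pays for its $\ell$ farthest clients, for any fixed $\ell$. It also gives a $(2+\eps)$-approximation for \textsc{Sum of Diameters}, matching the known hardness threshold.
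\end{abstract}

\section{Introduction}

We study the following family of facility location objectives. The input consists of a metric space on $n$ points, a set $C$ of \emph{clients}, a set $F$ of \emph{facilities}, opening costs $\open\colon F\to\R_{\geq 0}$, and integers $k,\ell\geq 1$. A solution opens at most $k$ facilities and assigns every client to one of them. Every open facility pays its opening cost and the distances to the $\ell$ farthest clients assigned to it (to all of them, if there are fewer than $\ell$). We call the problem of minimizing the total payment \textsc{Top-$\ell$ Facility Location}. Without opening costs, this objective was studied by Herold, Kipouridis and Spoerhase~\cite{HKS}, who gave a constant-factor approximation. Its two extreme cases are much older.

For $\ell\geq |C|$ we recover non-uniform \textsc{Facility Location} and \textsc{$k$-Median}. These are APX-hard in general metrics~\cite{GK}, so approximation schemes have been sought in restricted ones. Local search gives a polynomial-time approximation scheme (PTAS) in minor-free graphs when the opening costs are uniform~\cite{CKM}. Cohen-Addad, Pilipczuk and Pilipczuk~\cite{CPP} obtained a PTAS for non-uniform costs in planar graphs, and they stressed how few techniques besides local search are available for min-sum clustering. Embeddings into graphs of small treewidth have since supplied another one~\cite{CLPP,Le}. All of these results rely on the structure of the metric. In this paper we leave the metric arbitrary and restrict $\ell$ instead.

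For $\ell=1$ we get \textsc{Sum of Radii}. It models the placement of transmitters whose cost grows with their range, and it is a standard alternative to \textsc{$k$-Center} that is less prone to dissecting natural clusters. Charikar and Panigrahy~\cite{CP} gave a $3.504$-approximation, which was improved to $3.389$ by Friggstad and Jamshidian~\cite{FJ} and to $3+\eps$ by Buchem, Ettmayr, Rosado and Wiese~\cite{BERW}. A ratio of $2+\eps$ is achievable in time $f(k,\eps)\cdot n^{\Oh(1)}$~\cite{CXXZ}. On the other hand, Gibson, Kanade, Krohn, Pirwani and Varadarajan~\cite{GKKPV} showed that the problem, while NP-hard even in planar metrics, can be approximated within $1+\eps$ in time $n^{\Oh(\log n\cdot\log(n/\eps))}$. So it is unlikely to be APX-hard, and the natural question left open is whether it has a PTAS.

\medskip

Our main result is that it does, in every metric and with non-uniform opening costs, and that the same holds for every fixed $\ell$.

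\begin{theorem}\label{thm:main}
Given a \textsc{Top-$\ell$ Facility Location} instance and $0<\eps\leq 1/2$, one can compute in time
$$n^{\Oh(\ell\log^2(2\ell)+\ell\log(1/\eps))}$$
a solution that, with probability at least $1/2$, has cost at most $(1+\eps)$ times the optimum. In particular, \textsc{Sum of Radii} admits a randomized PTAS with running time $n^{\Oh(\log(1/\eps))}$.
\end{theorem}

The bound $k$ is never exceeded, and the success probability can be raised by repetition. The constants in the exponent are very large, and we have not tried to reduce them. For $\ell\geq|C|$ the theorem is no better than brute force, as one expects from APX-hardness. The dependence on $\eps$ cannot be improved.

\begin{theorem}\label{thm:lb}
Unless the randomized Exponential Time Hypothesis fails, there is no $(1+\eps)$-approximation algorithm for \textsc{Sum of Radii} with running time $f(\eps)\cdot n^{o(\log(1/\eps))}$ for a computable function $f$, even if $C=F$ and all opening costs are zero.
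\end{theorem}

We prove Theorem~\ref{thm:main} in a more general form, in which opening costs may depend on the load. Suppose that every client has one of $q$ colors, and for $K\subseteq C$ let $\load(K)\in\N^q$ count the clients of each color in $K$. Serving a nonempty set $K$ from a facility $f$ incurs the opening cost $\open(f,\load(K))$. A set $O$ of \emph{outliers} may be left unserved at the price $\out(\load(O))$. Both functions take values in $\R_{\geq0}\cup\{\infty\}$ and are given as tables. We call the instance \emph{mergeable} if for all facilities $f,f'$ and all nonzero loads $x,x'$ with $x+x'\leq\load(C)$ we have
\begin{equation}\label{eq:merge}
\min\{\open(f,x+x'),\ \open(f',x+x')\}\leq \open(f,x)+\open(f',x').
\end{equation}

\begin{theorem}\label{thm:general}
Theorem~\ref{thm:main} holds for mergeable instances with $q$ colors, with the exponent of the running time multiplied by $q$.
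\end{theorem}

Theorem~\ref{thm:main} is the case where $q=1$, opening costs ignore the load, and outliers are forbidden. Condition~\eqref{eq:merge} also permits a lower bound on the load of each facility, and a prescribed range for the fraction of each color in a cluster. The function $\out$ can impose a budget on the outliers of each color. Hence, for fixed $q$, every combination of these constraints admits a PTAS that violates none of them. Earlier work on such constraints for \textsc{Sum of Radii} in general metrics gave constant factors, in polynomial time~\cite{AS,BERW,BBC} or in time exponential in $k$~\cite{CDHRS}. The word ``mergeable'' is borrowed from that literature. We note three further consequences.

\begin{corollary}\label{cor:apps}
There are randomized algorithms that compute
\begin{itemize}
\item[(a)] a $(2+\eps)$-approximation for \textsc{Sum of Diameters}, in time $n^{\Oh(\log(1/\eps))}$;
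\item[(b)] a $(1+\eps)$-approximation for \textsc{Sum of Radii} with centers anywhere in Euclidean space $\R^d$, in time polynomial in $n$ and $d$ for fixed $\eps$;
\item[(c)] an optimum solution to \textsc{Sum of Radii} without opening costs, when distances are integers bounded by $\Delta\geq 2$, in time $n^{\Oh(\log\Delta)}$.
\end{itemize}
\end{corollary}

In \textsc{Sum of Diameters} one partitions the points into at most $k$ parts of minimum total diameter. The ratio $6+\eps$ follows from~\cite{BERW}, and every constant ratio below $2$ is NP-hard~\cite{DMRTW}, so (a) determines the approximation threshold. Item (c) improves the bound $n^{\Oh(\log n\log\Delta)}$ of~\cite{GKKPV}.

\medskip

We now outline the proof for $\ell=1$. It starts from the approach of Gibson et al.~\cite{GKKPV}. In an optimum solution, the clusters of radius at most $D$ that meet a set of diameter $D$ have total radius $\Oh(D)$, since otherwise we could merge them. Therefore a random partition of this set into parts of diameter $D/2$ cuts $\Oh(\log n)$ of them in expectation. Guessing these clusters at each of the $\Oh(\log n)$ distance scales takes quasi-polynomial time.

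Our first observation is that with probability $n^{-\Oh(1)}$ a suitable random partition cuts only $\Oh(1)$ of these clusters. We carve balls with exponentially distributed radii, as in Bartal's decomposition~\cite{Bartal}. Imagine that the radius of a growing ball jumps over every interval in which it would cut a cluster. A jump of length $x$ changes the likelihood by a factor $e^{\lambda x}$, where $\lambda$ is the rate. It also absorbs clusters of total diameter at least $x$, and these never have to be jumped over again. So the total change is $e^{\Oh(\lambda D)}$. To carve $t$ balls it suffices to take $\lambda=\Oh(D^{-1}\log t)$, so one of $t^{\Oh(1)}$ independent trials is likely to succeed. For the event that a single small ball is not cut, a bound of this type was proved by Mendel and Naor~\cite{MN}; we need it for almost all clusters at once.

Polynomially many trials at every scale would still give quasi-polynomial time. Our second observation is that the numbers of trials can be made to telescope. We carve the densest balls first, so a part that appears only after $t$ balls have been carved shrinks by a factor of $t$ within the next three scales. The product of the numbers of trials along any branch of the recursion is then polynomial. The telescoping of volume ratios is familiar from~\cite{FRT}, and repetition inside a recursion from~\cite{KS}. This step plays the role that the Lipschitz encoding of states plays in~\cite{CPP}. There, each of the $\Oh(\log n)$ portals costs a constant number of bits; here, each of the $\Oh(\log n)$ scales does, on average.

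The outcome is a family of polynomially many client sets. With constant probability it contains a hierarchical decomposition in which every set is crossed by $\Oh(1)$ small clusters of the optimum. This is the content of Section~\ref{sec:family}. In Section~\ref{sec:dp} we search this family by dynamic programming, and in Section~\ref{sec:lb} we prove Theorem~\ref{thm:lb}.

\section{Reducing to a polynomial family of client sets}\label{sec:family}

\paragraph*{Setup.}
We work with a mergeable instance whose optimum cost $\OPT$ is finite, and we assume that $n\geq2$ and $k,\ell\leq n$. We write $\log$ for the binary logarithm, $x^+$ for $\max(x,0)$, and $B(c,r)$ for the closed ball with center $c$ and radius $r$.

A solution partitions $C$ into a set of outliers and at most $k$ nonempty \emph{clusters}, and gives each cluster $K$ a \emph{center} $f_K\in F$. Let $\rad(K)$ be the largest of the distances $\dist(c,f_K)$ for $c\in K$, and let $\conn(K)$ be the sum of the $\ell$ largest ones. Thus $\rad(K)\leq\conn(K)\leq\ell\cdot\rad(K)$. As in~\cite{HKS}, we use the standard identity
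\begin{equation}\label{eq:top}
\conn(K)=\min_{r\geq0}\Big(\ell r+\sum_{c\in K}(\dist(c,f_K)-r)^+\Big).
\end{equation}
Indeed, every distance $x$ satisfies $x\leq r+(x-r)^+$, and the minimum is attained when $r$ is the $\ell$-th largest distance, or $0$ if $|K|<\ell$. We allow several clusters to share a center. This is harmless: by~\eqref{eq:merge} with $f=f'$, uniting them does not increase the cost.

\paragraph*{Bounding the number of scales.}
The cost of an optimum solution is a sum of at most $3n$ terms, each of which is a distance or a table entry. If $\OPT>0$, let $R$ be the largest of these terms, so that $R\leq\OPT\leq3nR$. If $\OPT=0$, let $R$ be the smallest positive finite distance or table entry (or $1$, if there is none). We try all $n^{\Oh(q)}$ candidates for $R$ and keep the best outcome. For distinct points $u,v$ put
$$\dist'(u,v)=\min(\dist(u,v),8nR)+\eps R/n.$$
This is a metric, and its optimum cost satisfies $\OPT'\leq\OPT+\eps R\leq4nR$.

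Consider a $(1+\eps)$-approximate solution for $\dist'$. Its cost is less than $8nR$, so the distance from each client to its center has not been truncated. Its original cost is therefore at most $(1+\eps)(\OPT+\eps R)$. If $\OPT>0$, this is at most $(1+\eps)^2\OPT$. If $\OPT=0$, this is less than $R$, so the original cost is zero.

Hence, up to rescaling $\eps$, it suffices to work with $\dist'$. After multiplying all distances and costs by a common factor, we may assume that
$$2\leq\dist(u,v)\leq 2^L\quad\textrm{for all }u\neq v,\qquad\textrm{where }L=\Oh(\log(n/\eps))\textrm{ is an integer}.$$
We fix an optimum solution of this instance and denote its cost by $\OPT$. For the remainder of this section, ``cluster'' means a cluster of this solution.

\paragraph*{Sparsity of the optimum.}
The following exchange argument is adapted from~\cite{GKKPV}. It is the only structural property of the optimum that we need.

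\begin{lemma}\label{lem:sparse}
Let $P\subseteq C$ have diameter at most $D$, and let $r\geq0$. Then the clusters of radius at most $r$ that meet $P$ have total radius at most $\ell(D+3r)$.
\end{lemma}
\begin{proof}
By repeated use of~\eqref{eq:merge}, we can unite all these clusters at one of their centers, say $f$, without increasing the total opening cost. Every client of the new cluster is within distance $2r$ of a point of $P$, and $f$ is within distance $r$ of a point of $P$. So the new cluster has radius at most $D+3r$ and connection cost at most $\ell(D+3r)$. By optimality, this is at least the total connection cost of the old clusters, and hence at least their total radius.
\end{proof}

\paragraph*{Pieces and decompositions.}
A \emph{piece} is a pair $(P,i)$, where $i\in\{0,\ldots,L\}$ is its \emph{level} and $P\subseteq C$ is a nonempty set of diameter at most $2^i$. Note that $i\geq1$ whenever $|P|\geq2$. A cluster $K$ is \emph{light} at level $i$ if $\rad(K)\leq2^i$, and it \emph{crosses} $P$ if it meets $P$ but is not contained in $P$. The \emph{width} of $(P,i)$ is the number of clusters that are light at level $i$ and cross $P$.

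A \emph{decomposition} of a piece is a rooted tree of pieces with that piece at the root, such that:
\begin{itemize}
\item the set in every leaf is a singleton; and
\item every other node $(P,i)$ has one or two children, whose sets partition $P$ and whose levels belong to $\{i-1,i\}$.
\end{itemize}
Its width is the maximum width of its nodes. Widths depend on the optimum solution, so the algorithm cannot evaluate them. The next lemma, proved in Section~\ref{sec:dp}, shows that it does not have to.

\begin{lemma}\label{lem:dp}
Suppose we are given an integer $s\geq1$ and a family $\Pp$ of pieces that contains all nodes of some decomposition of $(C,L)$ of width at most $s$. Then a solution of cost at most $(1+\eps)\OPT$ can be computed in time $|\Pp|^{\Oh(1)}\cdot n^{\Oh(q(s+\ell\log(\ell/\eps)))}$.
\end{lemma}

The rest of this section constructs such a family. We fix
$$\kappa=16\ln(256\ell)\qquad\textrm{and}\qquad a=64\ell\kappa,$$
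and we let $s$ be the least power of two with $s\geq a(11+\log s)$. Then $s=\Oh(\ell\log^2(2\ell))$.

\paragraph*{Carving one ball.}
Let $(P,i)$ be a piece with $i\geq1$ and let $t\geq8$ be an integer. Denote
$$b=2^{i-3}\qquad\textrm{and}\qquad\lambda=\frac{4\ln t}{b}.$$
A \emph{step} with parameter $t$ applied to $(P,i)$ does the following.
\begin{enumerate}
\item Choose $c\in P$ maximizing $|P\cap B(c,b)|$, breaking ties by a fixed rule.
\item Draw $X$ from the exponential distribution with rate $\lambda$, and set $\rho=b+\min(X,b)$.
\item Let $Q=P\cap B(c,\rho)$. Produce the \emph{carved piece} $(Q,i-1)$ and, if $Q\neq P$, the \emph{remainder} $(P\setminus Q,i)$.
\end{enumerate}
Since $c\in Q$ and $\diam(Q)\leq4b=2^{i-1}$, both pairs are indeed pieces. We say that this step takes place at level $i$.

For the analysis, let $\mathcal{K}$ be the set of clusters that are light at level $i$ and contained in $P$. The \emph{mass} of $(P,i)$ is $\sum_{K\in\mathcal{K}}\diam(K)$. By Lemma~\ref{lem:sparse} and the inequality $\diam(K)\leq2\,\rad(K)$,
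\begin{equation}\label{eq:mass}
\textrm{the mass of }(P,i)\textrm{ is at most }8\ell\cdot2^i=64\ell b.
\end{equation}
Let $\gain(\rho)$ be the total diameter of the clusters of $\mathcal{K}$ that meet $Q$. This is the mass of $(P,i)$ minus the mass of the remainder, the latter being zero if there is no remainder. The step \emph{cuts} a cluster $K\in\mathcal{K}$ if $K$ meets both $Q$ and $P\setminus Q$. This happens exactly when $\rho$ belongs to the interval
$$I_K=\Big[\min_{u\in K}\dist(c,u),\ \max_{u\in K}\dist(c,u)\Big),$$
whose length is at most $\diam(K)$. Let $N(\rho)$ be the number of clusters $K\in\mathcal{K}$ with $\rho\in I_K$. We call the radius $\rho$, and the step, \emph{good} if both of the following hold:
\begin{itemize}
\item[(G1)] $N(\rho)\leq\kappa\cdot\gain(\rho)/b$;
\item[(G2)] if $N(\rho)>0$, then $|\rho-\dist(c,f_K)|>b/(32s)$ for every cluster $K$ that is light at level $i$ and crosses $P$.
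\end{itemize}
Condition (G1) limits the number of clusters cut at one level. Condition (G2) keeps new cuts away from old ones, so that clusters cut at many different levels cannot pile up in one piece.

\begin{lemma}\label{lem:width}
Every piece obtained from $(C,L)$ by a sequence of good steps has width at most $s$.
\end{lemma}
\begin{proof}
Let $(P,i)$ be the piece. The steps of the sequence that take place at a fixed level $j$ are consecutive, and each but the first is applied to the remainder of the previous one. Their gains thus add up to at most the mass of the first piece at this level. By~\eqref{eq:mass} and (G1), these steps cut at most $64\ell\kappa=a$ clusters in total.

Let $\mathcal{X}$ be the set of clusters that are light at level $i$ and cross $P$. Every $K\in\mathcal{X}$ is light at all levels $j\geq i$ and meets every set of the sequence. It is contained in the first of these sets but not in the last, so exactly one step of the sequence cuts it.

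Suppose that $K,K'\in\mathcal{X}$, that $K'$ is cut at level $j$, and that $K$ is cut at a level higher than $j$. Let $c$ and $\rho$ be the center and the radius of the step that cuts $K'$. The cluster $K$ crosses the set to which this step is applied. As both clusters meet $P$, every client of $K'$ is within distance $2\cdot2^i+2^i+2^i=2^{i+2}$ of $f_K$. Moreover, there are $u,v\in K'$ with $\dist(c,u)\leq\rho<\dist(c,v)$. Together with (G2), this gives
$$\frac{2^{j-3}}{32s}<|\rho-\dist(c,f_K)|\leq2^{i+2},$$
that is, $j<i+10+\log s$. Consequently, apart from the highest level at which a member of $\mathcal{X}$ is cut, members of $\mathcal{X}$ are cut only at the $10+\log s$ levels starting from $i$. Hence $|\mathcal{X}|\leq a(11+\log s)\leq s$.
\end{proof}

A step may well be unlikely to be good. The following lemma, which is the core of the proof, says that in this case its good outcomes have a correspondingly large gain.

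\begin{lemma}\label{lem:step}
For a step with parameter $t$ applied to a piece of width at most $s$, we have
$$\E\left[\mathbf{1}[\rho\textrm{ is good}]\cdot e^{4\lambda\cdot\gain(\rho)}\right]\geq1-t^{-2}.$$
\end{lemma}
\begin{proof}
On $[b,2b)$ the radius has density $\lambda e^{-\lambda(\rho-b)}$. We ignore the nonnegative contribution of the event $\rho=2b$. Let
$$m(\rho)=\int_b^\rho N(x)\,dx=\sum_{K\in\mathcal{K}}|I_K\cap[b,\rho]|,$$
where $|\cdot|$ denotes length. Every cluster that contributes to this sum meets $B(c,\rho)$, and it contributes at most its diameter. Hence
\begin{equation}\label{eq:m}
m(\rho)\leq\gain(\rho)\leq64\ell b.
\end{equation}
Let $Z=\{\rho\in[b,2b)\colon N(\rho)=0\}$. This is a finite union of intervals, and all its elements are good. Writing $z(\rho)=|Z\cap[b,\rho]|$, we have
\begin{equation}\label{eq:z}
m(\rho)\geq\rho-b-z(\rho)\qquad\textrm{for }\rho\in[b,2b),
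\end{equation}
because $N\geq1$ on $[b,2b)\setminus Z$.

\medskip
\noindent\textbf{Case 1: $|Z|\geq b/2$.}
By~\eqref{eq:m} and~\eqref{eq:z}, the expectation is at least
$$\int_Z\lambda e^{-\lambda(\rho-b)}\cdot e^{\lambda m(\rho)}\,d\rho\ \geq\ \int_Z\lambda e^{-\lambda z(\rho)}\,d\rho\ =\ 1-e^{-\lambda|Z|}\ \geq\ 1-t^{-2}.$$
The equality holds because $z$ grows at unit speed on $Z$ and is constant elsewhere.

\medskip
\noindent\textbf{Case 2: $|Z|<b/2$.}
Let $J=[7b/4,2b)$. By~\eqref{eq:z} we have $m\geq b/4$ on $J$. Since $m$ is piecewise linear with derivative $N$,
$$\int_J\frac{N(\rho)}{m(\rho)}\,d\rho=\ln\frac{m(2b)}{m(7b/4)}\leq\ln(256\ell)=\frac{\kappa}{16}.$$
By~\eqref{eq:m}, a radius in $J$ that violates (G1) has $N(\rho)/m(\rho)>\kappa/b$. So such radii form a set of length at most $b/16$. As the piece has width at most $s$, the radii that violate (G2) form a set of length at most $s\cdot2b/(32s)=b/16$. Since $|J|=b/4$, the good radii in $J$ form a set of length at least $b/8$. At each of them the density is at least $\lambda e^{-\lambda b}$ and the gain is at least $b/4$. The expectation is therefore at least
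$$\frac b8\cdot\lambda e^{-\lambda b}\cdot e^{\lambda b}=\frac{\ln t}{2}\geq1,$$
as $t\geq8$.
\end{proof}

A \emph{trial} with parameter $t$ applies a step with parameter $t$ to a piece, then another one to the remainder, and so on, until $t$ steps have been made or there is no remainder. It is \emph{good} if all its steps are good.

\begin{corollary}\label{cor:trial}
Suppose $(P,i)$ was obtained from $(C,L)$ by good steps. Then a trial with parameter $t$ applied to $(P,i)$ is good with probability at least $\frac12t^{-1024\ell}$.
\end{corollary}
\begin{proof}
For $0\leq j\leq t$, let $G_j$ be the total gain of the first $j$ steps. Let $Y_j=e^{4\lambda G_j}$ if these steps are all good, and $Y_j=0$ otherwise. If the trial stops early, the sequence stays constant from then on. As long as all steps have been good, the current piece has width at most $s$ by Lemma~\ref{lem:width}. So Lemma~\ref{lem:step}, applied conditionally on the earlier steps, gives $\E[Y_j]\geq(1-t^{-2})\E[Y_{j-1}]$. Thus $\E[Y_t]\geq(1-t^{-2})^t\geq1/2$. On the other hand, $G_t\leq64\ell b$ by~\eqref{eq:mass}, so $Y_t\leq e^{256\ell\lambda b}=t^{1024\ell}$. The claim follows, because $Y_t=0$ unless the trial is good.
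\end{proof}

\paragraph*{Generating the family.}
The family $\Pp$ consists of all pieces recorded during the call $\Carve(C,L,8)$ of Algorithm~\ref{alg:carve}, where all random choices are independent. Each iteration of the outer loop performs one trial. The parameter is squared whenever a trial fails to exhaust the set, and it is reset to $8$ whenever the level drops.

\begin{algorithm}[ht]
\DontPrintSemicolon
record $(P,i)$\;
\lIf{$|P|=1$}{\Return}
\For{$t^{1024\ell+1}$ iterations}{
  $P'\leftarrow P$\;
  \For{$t$ iterations, as long as $P'\neq\emptyset$}{
    record $(P',i)$\;
    apply a step with parameter $t$ to $(P',i)$, obtaining the carved piece $(Q,i-1)$\;
    call $\Carve(Q,i-1,8)$ independently $t$ times\;
    $P'\leftarrow P'\setminus Q$\;
  }
  \lIf{$P'\neq\emptyset$}{call $\Carve(P',i,t^2)$ independently $t$ times}
}
\caption{$\Carve(P,i,t)$}\label{alg:carve}
\end{algorithm}

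Every recursive call decreases $i+|P|$, so the recursion has depth at most $L+n$. We first bound its size.

\begin{lemma}\label{lem:size}
For all outcomes of the random choices, $\Carve(C,L,8)$ runs in time $(n/\eps)^{\Oh(\ell)}$. In particular, $|\Pp|\leq(n/\eps)^{\Oh(\ell)}$.
\end{lemma}
\begin{proof}
Consider a branch of the recursion tree, from the root to a leaf. It visits consecutive levels $L,L-1,\ldots,i_0$. For a visited level $i$, let $n_i$ be the size of the set in the first call at this level, and let $t_i$ be the parameter of the last call at this level. Put $n_i=1$ for all integers $i<i_0$. We claim that
\begin{equation}\label{eq:ti}
t_i\leq8\,(n_i/n_{i-3})^2\qquad\textrm{for every visited level }i.
\end{equation}

This is clear if $t_i=8$. Otherwise, the set $P'$ in the last call at level $i$ is what remains after $\sqrt{t_i}$ steps applied to a set of size at most $n_i$. Let
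$$\nu=\max_{c\in P'}|P'\cap B(c,2^{i-3})|\geq1.$$
Each of those steps was applied to a superset of $P'$, and it removed a ball of radius $2^{i-3}$ with the largest number of points. So each of them removed at least $\nu$ points, and $\nu\leq n_i/\sqrt{t_i}$. If the branch visits level $i-3$, then its first set there is a subset of $P'$ of diameter at most $2^{i-3}$, so $n_{i-3}\leq\nu$. If it does not, then $n_{i-3}=1\leq\nu$ as well. This proves~\eqref{eq:ti}.

The parameters of the calls at level $i$ are $8,8^2,8^4,\ldots,t_i$, and their product is at most $t_i^2$. By~\eqref{eq:ti}, the product of all parameters on the branch is at most
$$\prod_{i=i_0}^Lt_i^2\ \leq\ 64^{L+1}\prod_{i=i_0}^L\Big(\frac{n_i}{n_{i-3}}\Big)^4\ \leq\ 64^{L+1}n^{12}\ =\ (n/\eps)^{\Oh(1)}.$$
A call with parameter $t$ makes at most $t^{1024\ell+1}\cdot(t+1)t\leq t^{1028\ell}$ recursive calls. Thus the product of the numbers of children along any branch is at most some $M=(n/\eps)^{\Oh(\ell)}$. A walk from the root that always moves to a uniformly random child reaches each leaf with probability at least $1/M$, so there are at most $M$ leaves. The depth is at most $L+n$, and each call spends time $(n/\eps)^{\Oh(\ell)}$ outside its recursive calls. The bound follows.
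\end{proof}

\begin{lemma}\label{lem:success}
With probability at least $3/4$, the family $\Pp$ contains all nodes of a decomposition of $(C,L)$ of width at most $s$.
\end{lemma}
\begin{proof}
Say that a call $\Carve(P,i,t)$ \emph{succeeds} if the pieces recorded during it, recursive calls included, contain a decomposition of $(P,i)$ of width at most $s$. We show by induction on $i+|P|$ that if $(P,i)$ was obtained from $(C,L)$ by good steps, then the call succeeds with probability at least $3/4$. For $|P|=1$ it always succeeds, by Lemma~\ref{lem:width}.

Let $|P|\geq2$, and condition on the outcome of a good trial. All pieces of this trial are obtained from $(C,L)$ by good steps, so they have width at most $s$. At most $t+1$ of them are passed to recursive calls, namely the carved pieces and the last remainder. By induction, with probability at least $1-(t+1)4^{-t}\geq1/2$, each of these pieces has a successful call. Attaching the resulting decompositions to the tree formed by the steps of the trial gives a decomposition of $(P,i)$ of width at most $s$.

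By Corollary~\ref{cor:trial}, each iteration of the outer loop thus makes the call succeed with probability at least $\frac14t^{-1024\ell}$. There are $t^{1024\ell+1}$ independent iterations, so the call fails with probability at most $e^{-t/4}\leq e^{-2}<1/4$.
\end{proof}

Sampling real numbers causes no difficulty. The outcome of a step depends only on the position of $\rho$ among at most $n$ distances. With polynomially many random bits per step, the whole run can therefore be simulated up to total variation distance $1/4$.

We can now derive the algorithmic results from Lemma~\ref{lem:dp}.

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:general}]
Bound the number of scales as described above, compute $\Pp$, and apply Lemma~\ref{lem:dp}. By Lemma~\ref{lem:success}, allowing for the simulation error, we obtain a $(1+\eps)$-approximate solution with probability at least $1/2$. By Lemma~\ref{lem:size}, the running time is
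$$(n/\eps)^{\Oh(\ell)}\cdot n^{\Oh(q(s+\ell\log(\ell/\eps)))}=n^{\Oh(q\ell\log^2(2\ell)+q\ell\log(1/\eps))},$$
where we used $s=\Oh(\ell\log^2(2\ell))$ and $1/\eps\leq n^{\log(1/\eps)}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:apps}]
In each case we apply Theorem~\ref{thm:main} with $\ell=1$ and zero opening costs, rescaling $\eps$ where needed. For (a), take $F=C$. A part of diameter $D$ has radius at most $D$ around any of its points, and a cluster of radius $r$ has diameter at most $2r$. For (b), we use a theorem of B\u{a}doiu and Clarkson~\cite{BC}: every finite set $K\subseteq\R^d$ has a subset $K'$ of size $\Oh(1/\eps)$ such that all of $K$ lies within distance $(1+\eps)r$ of the center of the smallest ball enclosing $K'$, where $r$ is the radius of the smallest ball enclosing $K$. So we let $F$ consist of the centers of the smallest enclosing balls of all sets of $\Oh(1/\eps)$ clients. For (c), the optimum is an integer not larger than $\Delta$, so $\eps=1/(2\Delta)$ gives an exact solution.
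\end{proof}

\section{Dynamic programming over the family}\label{sec:dp}

\subsection{Overview}

We build solutions for the sets of $\Pp$ from the smallest to the largest. A state for a piece $(P,i)$ should describe the clusters that cross $P$, and these are of three kinds.

There are at most $s$ light ones, and we store the center, the radius and the partial load of each. We store the same data for the clusters with radius between $2^i$ and roughly $2^i\ell/\eps$. By Lemma~\ref{lem:sparse} there are $\Oh(\ell)$ of them per scale, which is the source of the term $\log(1/\eps)$ in the exponent. Finally, a cluster with an even larger radius can serve all clients of $P$ equally well, once its radius is increased slightly. We do not store such clusters at all. Their clients are put in a common \emph{pool}, of which we remember only the load, and are handed out later, when the level is high enough for the cluster to be stored.

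\subsection{Proof of Lemma~\ref{lem:dp}}

Denote
$$\delta=\eps/\ell\qquad\textrm{and}\qquad w=s+7\ell\lceil\log(2/\delta)\rceil.$$
A \emph{label} is a pair $(f,r)$, where $f\in F$ and $r=r_1+\delta r_2$ for some $r_1,r_2\in\{0\}\cup\{\dist(c,f)\colon c\in C\}$. There are $\Oh(n^3)$ labels. The number $r$ serves as the threshold in~\eqref{eq:top}.

\paragraph*{Partial solutions.}
A \emph{partial solution} on a set $P\subseteq C$ is a partition of $P$ into a set of outliers, a pool, at most $k$ \emph{closed groups}, and at most $2w$ \emph{active groups}. Every group is nonempty and has a label. Every client $c$ in a group with label $(f,r)$ carries a \emph{charge}, which is at least $(\dist(c,f)-r)^+$. The \emph{value} of the partial solution is the sum of all charges plus, for every closed group $K$ with label $(f,r)$, the amount $\open(f,\load(K))+\ell r$.

The \emph{signature} of a partial solution consists of the number of closed groups, the load of the outliers, the load of the pool, and the multiset of pairs (label, load) of the active groups. There are $n^{\Oh(qw)}$ signatures.

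\paragraph*{Transitions.}
We derive partial solutions on the sets $P$ that occur in $\Pp$ by the following operations. An operation is allowed only if its result respects the bounds on the numbers of groups.
\begin{description}
\item[Start.] If $|P|=1$, put the client in the pool or make it an outlier.
\item[Join.] If $P$ is the disjoint union of two sets occurring in $\Pp$, combine partial solutions on them. The outliers are united, the pools are united, and all groups are kept.
\item[Assign.] Turn a nonempty subset of the pool into a new active group with any label $(f,r)$. Each of its clients is charged $(\max_{u\in P}\dist(u,f)-r)^+$.
\item[Merge.] Unite two active groups that have the same label.
\item[Close.] Declare an active group closed.
\end{description}
In \textbf{Assign} the charge does not depend on which clients are taken. Hence, for a given set $P$, the possible changes of the signature and the accompanying increases of the value depend only on signatures. Moreover, each of the last three operations decreases twice the size of the pool plus the number of active groups. So, processing the sets in order of size, we can compute a derivable partial solution of minimum value for every set and every signature. This takes total time $|\Pp|^{\Oh(1)}\cdot n^{\Oh(qw)}$.

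Among the stored partial solutions on $C$ with an empty pool and no active groups, we choose one that minimizes the value plus the price of the outliers. We return its closed groups as clusters. By~\eqref{eq:top}, the cost of the returned solution is at most the minimized quantity. It remains to show that this quantity is at most $(1+\eps)\OPT$.

\paragraph*{Approximation guarantee.}
For a cluster $K$ of the optimum, let $\tau_K$ be its $\ell$-th largest client--center distance, or $0$ if $|K|<\ell$. Thus $\tau_K$ attains the minimum in~\eqref{eq:top}. Give $K$ the label $(f_K,\tau_K+\delta\cdot\rad(K))$. Call $K$ \emph{huge} at level $j$ if $\delta\cdot\rad(K)>2^j$.

The \emph{$j$-trace} of the optimum on a set $P$ is defined as follows. Its outliers are the outliers of the optimum that lie in $P$. Its pool consists of the clients of $P$ whose clusters are huge at level $j$. Every other cluster $K$ that meets $P$ gives a group $K\cap P$ with the label of $K$, which is closed if $K\subseteq P$ and active otherwise. A client $c$ of this group is charged $(\dist(c,f_K)-\tau_K)^+$.

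Fix a decomposition of $(C,L)$ of width at most $s$ with all nodes in $\Pp$. Let $(P,i)$ be one of its nodes and let $j\in\{i,i+1\}$. At most $s$ active groups of the $j$-trace on $P$ come from clusters that are light at level $i$. The others come from clusters with radius in $(2^i,2^{i+1}/\delta]$. By Lemma~\ref{lem:sparse}, for every $r\geq2^i$, at most $\ell(2^i+6r)/r\leq7\ell$ clusters with radius in $(r,2r]$ meet $P$. So the $j$-trace has at most $w$ active groups.

Say that a trace is \emph{matched} if some derivable partial solution on the same set has the same signature and no larger value. We prove by bottom-up induction that for every node $(P,i)$, both the $i$-trace and the $(i+1)$-trace on $P$ are matched.

Consider first the $i$-trace. If the node is a leaf with $P=\{c\}$, we apply \textbf{Start}. If $c$ belongs to a cluster $K$ that is not huge at level $i$, we then apply \textbf{Assign} with the label of $K$, which charges at most $(\dist(c,f_K)-\tau_K)^+$, and we close the group if $K=\{c\}$. If the node is not a leaf, then its children have levels $i$ or $i-1$, so the $i$-traces on their sets are matched. With one child there is nothing to prove. With two children we apply \textbf{Join}, which yields at most $2w$ active groups. We then merge the pairs of groups that stem from the same cluster, and close the groups whose clusters are contained in $P$. This matches the $i$-trace on $P$.

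To pass to the $(i+1)$-trace, consider in turn the clusters $K$ that meet $P$ and are huge at level $i$ but not at level $i+1$. For each of them we apply \textbf{Assign}, with the label of $K$, to a subset of the pool with load $\load(K\cap P)$, and we close the new group if $K\subseteq P$. There are never more than $w+1\leq2w$ active groups. Since $\diam(P)\leq2^i<\delta\cdot\rad(K)$, for every $c\in K\cap P$ we have
$$\Big(\max_{u\in P}\dist(u,f_K)-\tau_K-\delta\cdot\rad(K)\Big)^+\leq(\dist(c,f_K)-\tau_K)^+.$$
So the new charges add up to no more than in the trace, and the $(i+1)$-trace is matched. This completes the induction.

No cluster is huge at level $L$, so the $L$-trace on $C$ has an empty pool and no active groups. By~\eqref{eq:top} and the choice of $\tau_K$, its value equals
$$\sum_K\big(\open(f_K,\load(K))+\conn(K)+\ell\delta\cdot\rad(K)\big).$$
We have $\ell\delta\cdot\rad(K)\leq\eps\cdot\conn(K)$. Hence this value, together with the price of the outliers, is at most $(1+\eps)\OPT$. As the trace is matched, Lemma~\ref{lem:dp} follows.\qed

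\section{Matching lower bound}\label{sec:lb}

We reduce from \textsc{Dominating Set}. Under the Exponential Time Hypothesis, deciding whether an $N$-vertex graph has a dominating set of size at most $k$ is not possible in time $f(k)\cdot N^{o(k)}$ for any computable function $f$~\cite{CHKX}. Under the randomized version of the hypothesis, the same holds for randomized algorithms. The construction uses geometrically growing radii, an idea from the NP-hardness proof of Gibson et al.~\cite{GKKPV}. We claim no novelty for the gadget, and include it to show that Theorem~\ref{thm:main} is tight.

\begin{proof}[Proof of Theorem~\ref{thm:lb}]
Given a nonempty graph $H$ and an integer $k\geq1$, we build an edge-weighted graph. Its vertex set consists of $V(H)$ and, for every $i\in\{1,\ldots,k\}$, a copy $V_i=\{v_i\colon v\in V(H)\}$ of $V(H)$ and a set $Z_i$ of $k+1$ further vertices. Every vertex $v_i$ is joined by edges of length $2^i$ to all other vertices of $V_i$, to all vertices of $Z_i$, and to the closed neighborhood $N_H[v]\subseteq V(H)$. There are no other edges. We use the shortest-path metric, and all vertices are both clients and facilities. We claim that there is a solution of cost at most $W=\sum_{i=1}^k2^i$ if and only if $H$ has a dominating set of size at most $k$.

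We have $B(v_i,2^i)=V_i\cup Z_i\cup N_H[v]$. So a dominating set, listed with repetitions if necessary, yields a solution of cost at most $W$.

Conversely, consider a solution of cost at most $W$. For each $i$, pick a vertex $z_i\in Z_i$ that is not a center. It is at distance $2^i$ from the vertices of $V_i$, and at distance at least $2^{i+1}$ from every other vertex. For $j\neq i$, it is at distance at least $2^{i+1}+2^j$ from $V_j$. Take a cluster $K$ for which $I=\{i\colon z_i\in K\}$ is nonempty, and let $j=\max I$.
\begin{itemize}
\item If $f_K\notin V_j$, then $\rad(K)\geq2^{j+1}>\sum_{i\in I}2^i$.
\item If $f_K\in V_j$ and $I$ has a second largest element $j'$, then $\rad(K)\geq2^j+2^{j'+1}>\sum_{i\in I}2^i$.
\item If $f_K\in V_j$ and $I=\{j\}$, then $\rad(K)\geq2^j$.
\end{itemize}
Since the total cost is at most $W$, only the last case occurs, and always with equality. So the solution has, for each $j$, a cluster of radius $2^j$ centered in $V_j$, and it has no other clusters. These clusters cover $V(H)$, hence their centers are copies of vertices that form a dominating set.

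All costs are integers and $W<2^{k+1}$. Therefore a $(1+\eps)$-approximation with $\eps=2^{-k-1}$ decides the instance $(H,k)$. The metric has $\Oh(k|V(H)|+k^2)$ points, so running time $f(\eps)\cdot n^{o(\log(1/\eps))}$ would contradict the lower bound for \textsc{Dominating Set}.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{AS} S.~Ahmadian and C.~Swamy. Approximation algorithms for clustering problems with lower bounds and outliers. In \emph{ICALP}, 2016.

\bibitem{BC} M.~B\u{a}doiu and K.~L. Clarkson. Smaller core-sets for balls. In \emph{SODA}, 2003.

\bibitem{BBC} S.~Bagheri Nezhad, S.~Bandyapadhyay, and T.~Chen. Polynomial-time constant-approximation for fair sum-of-radii clustering. In \emph{ESA}, 2025.

\bibitem{Bartal} Y.~Bartal. Probabilistic approximation of metric spaces and its algorithmic applications. In \emph{FOCS}, 1996.

\bibitem{BERW} M.~Buchem, K.~Ettmayr, H.~K.~K. Rosado, and A.~Wiese. A $(3+\eps)$-approximation algorithm for the minimum sum of radii problem with outliers and extensions for generalized lower bounds. In \emph{SODA}, 2024.

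\bibitem{CDHRS} L.~Carta, L.~Drexler, A.~Hennes, C.~R\"osner, and M.~Schmidt. FPT approximations for fair $k$-min-sum-radii. In \emph{ISAAC}, 2024.

\bibitem{CP} M.~Charikar and R.~Panigrahy. Clustering to minimize the sum of cluster diameters. \emph{J. Comput. Syst. Sci.}, 68(2):417--441, 2004.

\bibitem{CHKX} J.~Chen, X.~Huang, I.~A. Kanj, and G.~Xia. Strong computational lower bounds via parameterized complexity. \emph{J. Comput. Syst. Sci.}, 72(8):1346--1367, 2006.

\bibitem{CXXZ} X.~Chen, D.~Xu, Y.~Xu, and Y.~Zhang. Parameterized approximation algorithms for sum of radii clustering and variants. In \emph{AAAI}, 2024.

\bibitem{CKM} V.~Cohen-Addad, P.~N. Klein, and C.~Mathieu. Local search yields approximation schemes for $k$-means and $k$-median in Euclidean and minor-free metrics. In \emph{FOCS}, 2016.

\bibitem{CLPP} V.~Cohen-Addad, H.~Le, Ma.~Pilipczuk, and Mi.~Pilipczuk. Planar and minor-free metrics embed into metrics of polylogarithmic treewidth with expected multiplicative distortion arbitrarily close to~1. In \emph{FOCS}, 2023.

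\bibitem{CPP} V.~Cohen-Addad, Ma.~Pilipczuk, and Mi.~Pilipczuk. A polynomial-time approximation scheme for facility location on planar graphs. In \emph{FOCS}, 2019. arXiv:1904.10680.

\bibitem{DMRTW} S.~Doddi, M.~V. Marathe, S.~S. Ravi, D.~S. Taylor, and P.~Widmayer. Approximation algorithms for clustering to minimize the sum of diameters. \emph{Nordic J. Comput.}, 7(3):185--203, 2000.

\bibitem{FRT} J.~Fakcharoenphol, S.~Rao, and K.~Talwar. A tight bound on approximating arbitrary metrics by tree metrics. \emph{J. Comput. Syst. Sci.}, 69(3):485--497, 2004.

\bibitem{FJ} Z.~Friggstad and M.~Jamshidian. Improved polynomial-time approximations for clustering with minimum sum of radii or diameters. In \emph{ESA}, 2022.

\bibitem{GKKPV} M.~Gibson, G.~Kanade, E.~Krohn, I.~A. Pirwani, and K.~Varadarajan. On metric clustering to minimize the sum of radii. \emph{Algorithmica}, 57(3):484--498, 2010. Preliminary version in \emph{SWAT}, 2008.

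\bibitem{GK} S.~Guha and S.~Khuller. Greedy strikes back: Improved facility location algorithms. \emph{J. Algorithms}, 31(1):228--248, 1999.

\bibitem{HKS} M.~G. Herold, E.~Kipouridis, and J.~Spoerhase. Clustering to minimize cluster-aware norm objectives. In \emph{SODA}, 2025.

\bibitem{KS} D.~R. Karger and C.~Stein. A new approach to the minimum cut problem. \emph{J. ACM}, 43(4):601--640, 1996.

\bibitem{Le} H.~Le. Planar graphs embed into graphs with treewidth $O(\log n/\epsilon)$. arXiv:2611.31072, 2026.

\bibitem{MN} M.~Mendel and A.~Naor. Ramsey partitions and proximity data structures. \emph{J. Eur. Math. Soc.}, 9(2):253--275, 2007.

\end{thebibliography}

\end{document}
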